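# On the rigidity of reflectionless measures in higher codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jaye and Nazarov asked whether an $n$-Ahlfors regular measure in $\mathbb R^d$ whose $n$-dimensional Riesz transform vanishes weakly on its support must be flat. We show, in every dimension and codimension and with no hypothesis at infinity, that this is so unless the singular set has Hausdorff dimension strictly between $n-1$ and $n$. In particular the answer is affirmative for all stratified supports, with free edges and junctions allowed. For $n=2,3$ and any $d$ we prove flatness with no geometric hypothesis when the equation also holds at every point of the support. The main tools are a positivity inequality for arbitrary varifolds and a positive definite kernel which detects cones. The weak form of the question remains open for fractal singular sets.

## 1 Introduction

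Let $2\le n<d$ be integers and let $K(x)=x/|x|^{n+1}$. A nonzero Radon measure $\mu$ on $\mathbb R^d$ with support $E$ is *Ahlfors regular* with constant $A$ if $\mu(B(x,\ell))\le A\ell^n$ for all balls and $\mu(B(x,\ell))\ge A^{-1}\ell^n$ for all balls centered on $E$. For $f\in \mathrm{Lip}_c(\mathbb R^d)$ and $B_L=B(0,L)$ put

$$\langle f\rangle_L:=\frac12\iint_{B_L\times B_L}K(x-y)\,(f(x)-f(y))\,d\mu(x)\,d\mu(y).$$

The measure is *reflectionless* if

$$\lim_{L\to\infty}\langle f\rangle_L=0\quad\text{whenever }\int f\,d\mu=0. \tag{1}$$

We write $\mathcal R$ for the class of reflectionless measures that are Ahlfors regular with constant $A$. The basic examples are the *flat* measures, the constant multiples of $\mathcal H^n$ on an $n$-plane. Jaye and Nazarov [9, Question 1.2(b)] asked whether there are any others, and the question is repeated by Tolsa in [14, Question 4.10].

One reason for its interest is that an affirmative answer implies the David–Semmes conjecture [9]. That conjecture was proved by Mattila, Melnikov and Verdera [10] in the plane, by Nazarov, Tolsa and Volberg [11] in codimension one, and recently by OpenAI [12] in the remaining codimensions. These results say that a reflectionless measure is nearly flat at most locations and scales, which is much weaker than flatness. The classification is known in dimension one (see [7, 14]), and [14] lists every $n\ge2$ as open. Chen, Liu and Liu [1] have since obtained flatness under hypotheses at infinity: for Lipschitz graphs of finite $\dot H^{1/2}$ energy whose density is an $L^2$ perturbation of a constant, and for measures that are already flat outside a compact set.

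### 1.1 The Size of the Singular Set

Let $\mu_{x,\ell}(F):=\ell^{-n}\mu(x+\ell F)$. A *tangent measure* at $x\in E$ is a weak limit of $\mu_{x,\ell_i}$ with $\ell_i\to0$. We call $x$ *regular* if some tangent measure at $x$ is flat, and denote by $S$ the set of the remaining points of $E$.

**Theorem 1.1.** *There is $\varepsilon=\varepsilon(n,d,A)>0$ with the following property. If $\mu\in\mathcal R$ is not flat, then $S$ is closed and nonempty, $E\setminus S$ is a $C^{1,3/4}$ submanifold, $\dim_H S\le n-\varepsilon$, and*

$$\mathcal H^{n-1+\varepsilon}_\infty\big(S\cap B(x,\ell)\big)\ge\varepsilon\,\ell^{\,n-1+\varepsilon}\qquad\text{for all }x\in S,\ \ell>0.$$

*In particular, $\mu\in\mathcal R$ is flat if $E$ is a $C^1$ submanifold of dimension $n$ outside a closed set of Hausdorff dimension at most $n-1$.*

The last assertion covers all subanalytic supports and all $C^1$ manifolds with boundary. The dimension $n-1$ is critical here. A surface with a free edge need not contain any cycle, so that topological arguments do not reach it.

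### 1.2 Dimensions Two and Three

The pointwise form of equation (1) is

$$\lim_{\epsilon\to0}\int\Big(K(x-y)\mathbf 1_{|x-y|>\epsilon}-K(x'-y)\mathbf 1_{|x'-y|>\epsilon}\Big)\,d\mu(y)=0\quad\text{for all }x,x'\in E. \tag{2}$$

In low dimension we can classify these solutions whatever the size of $S$.

**Theorem 1.2.** *Let $n\in\{2,3\}$, let $d>n$ be arbitrary, and let $\mu\in\mathcal R$. Then $\mu$ is flat in each of the following cases:*

*i. $\mu$ satisfies (2);*

*ii. $E\setminus S$ has finitely many connected components;*

*iii. $\mu$ is a cone, that is, $\mu_{0,\ell}=\mu$ for all $\ell>0$.*

*If $\mu$ is not flat, every point of $S$ is the initial point of a bi-Lipschitz embedding of $[0,\infty)$ into $S$.*

These theorems do not answer the question of Jaye and Nazarov in full. What is left of it is

**Open Problem 1.3.** Can a measure in $\mathcal R$ have $n-1<\dim_H S<n$?

### 1.3 An Inequality for Varifolds

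For $t>0$ let

$$K_t(z):=\frac{z}{(|z|^2+t^2)^{(n+1)/2}},\qquad H_t(z):=DK_t(z)=\frac{(|z|^2+t^2)I-(n+1)\,z\otimes z}{(|z|^2+t^2)^{(n+3)/2}}.$$

We pass the critical dimension by means of the following result, which requires no smoothness, orientation or tangency.

**Theorem 1.4.** *Let $\nu$ be a finite positive measure on $\mathbb R^d$ and let $x\mapsto P_x$ be a Borel field of orthogonal projections of rank $n$. Then for every $t>0$*

$$\iint P_x:H_t(x-y)\,d\nu(x)\,d\nu(y)\ \ge\ \frac1n\iint (P_xP_y):H_t(x-y)\,d\nu(x)\,d\nu(y)\ \ge\ 0 .$$

The left side is the integral of the divergence along $P$ of the regularized Riesz transform of $\nu$. The middle term is a Riesz energy of the first variation $\operatorname{div}(P\nu)$.

Section 2 introduces the potential of a reflectionless measure and establishes partial regularity. Theorem 1.4 is proved in Section 3, and in Section 4 we exclude cycles from the support. Theorems 1.1 and 1.2 follow in Sections 5 and 6.

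## 2 Preliminaries

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n,d,A$. We fix $\alpha=3/4$. The class $\mathcal R$ is invariant under $\mu\mapsto\mu_{x,\ell}$, and $\mathcal R_0:=\{\mu\in\mathcal R:0\in E\}$ is weakly compact [8, 9]. By Ahlfors regularity, weak convergence implies local Hausdorff convergence of the supports. We identify $\mathbb R^d$ with the hyperplane $\{t=0\}$ of $\mathbb R^{d+1}$, whose points are written $X=(x,t)$.

### The potential

Fix $f_0\in\mathrm{Lip}_c$ with $\int f_0\,d\mu=1$ and set

$$h_L(X):=-\frac1{n-1}\int_{B_L}|X-y|^{1-n}\,d\mu(y)-\langle f_0\rangle_L\cdot x .$$

If $\operatorname{supp}f_0\subset B_{R/2}$, $L>R$ and $X\notin E$, then

$$\nabla h_L(X)=\int_{B_R}K(X-y)\,d\mu(y)-\langle f_0\rangle_R+\int_{B_L\setminus B_R}\!\int\big[K(X-y)-K(z-y)\big]f_0(z)\,d\mu(z)\,d\mu(y). \tag{3}$$

Hence $h_L-h_L(0)$ converges locally uniformly to a continuous function $h$, even in $t$, which we call the *potential* of $\mu$. Up to an additive constant it depends neither on the choice of origin nor, by (1), on $f_0$. The potential of $\mu_{x,\ell}$ is $h(x+\ell\,\cdot)/\ell$, and

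$$D^2h(X)=\int DK(X-y)\,d\mu(y)\in L^1_{loc}(\mathbb R^{d+1}). \tag{4}$$

**Lemma 2.1.** *One has $|\nabla h|\le C$, and*

$$\lim_{t\to0}\int f(x)\,\nabla_xh(x,t)\,d\mu(x)=0\qquad\text{for all } f\in L^1(\mu). \tag{5}$$

*If $\mu_i\to\mu$ in $\mathcal R$, the potentials converge locally uniformly, and their gradients converge locally uniformly off $E$. The potential of $\rho\mathcal H^n|_V$, for an $n$-plane $V$ and a constant $\rho$, is $c_n\rho\operatorname{dist}(\cdot,V)$ with $c_n>0$.*

*Proof.* Given $X\notin E$, place the origin at a nearest point of $E$, take $R=4|X|$, and let $f_0$ be a normalized bump at that scale. Each term of (3) is then bounded by $C$. (This is the Cotlar-type estimate of [8].) Formula (3) with $L=\infty$ passes to weak limits when $\mu(\partial B_R)=0$, which gives the convergence statements.

By antisymmetry,

$$\int f_0\,\nabla_xh_L(\cdot,t)\,d\mu=\frac12\iint_{B_L\times B_L}(K_t-K)(x-y)\,(f_0(x)-f_0(y))\,d\mu\,d\mu .$$

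Since $|K_t-K|(z)\le C|z|^{-n}\min\{1,t^2/|z|^2\}$, this tends to $0$ with $t$, uniformly in $L$. The admissible $f_0$ span a dense subspace of $L^1(\mu)$, so (5) follows. The last assertion is a direct computation. □

We record two consequences. First, since $\nabla_xh(x,a)-\nabla_xh(x,b)=\int(K_a-K_b)(x-y)\,d\mu(y)$,

$$\Big|\int_{a<|x-y|<b}K(x-y)\,d\mu(y)\Big|\le C\qquad(0<a<b<\infty). \tag{6}$$

Second, $h$ is constant on any connected relatively open part of $E$ that is a $C^1$ manifold. Indeed $\mu$ is comparable to $\mathcal H^n$ there, so by (5) the tangential gradients of $h(\cdot,t)$ tend weakly to zero.

The next lemma uses the touching argument of Vihtilä [15]; compare also [12].

**Lemma 2.2.** *Let $\mu\in\mathcal R$. If $E$ lies in an $n$-plane, then $\mu$ is flat. In any case there are $x_i\in E$ and $\ell_i>0$ such that $\mu_{x_i,\ell_i}$ converges to a flat measure.*

*Proof.* Suppose $E$ is a proper subset of an affine subspace $V$, and let $x\in E$ be nearest to some point of $V\setminus E$. A tangent measure $\sigma$ at $x$ lives in a half-space $\{y\cdot e\ge0\}$ of $V-x$. By (6), $\int (y\cdot e)|y|^{-n-1}d\sigma<\infty$. So the tangent measures of $\sigma$ at $0$ live in a subspace of dimension $\dim V-1$.

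This is impossible if $\dim V=n$. In that case, therefore, $E=V$ and $h$ is constant on $V$. On $V\times(0,\infty)$ the function $h$ is harmonic and Lipschitz, so $\partial_th$ is constant. As $\partial_th$ is a multiple of the Poisson integral of $\mu$, the measure is flat.

If $\dim V>n$, then $E\neq V$ automatically. We lower the dimension until it equals $n$ and take a diagonal sequence. □

### Partial regularity

Fix a continuous $\eta_0$ with $\mathbf 1_{[0,1]}\le\eta_0\le\mathbf 1_{[0,2]}$. For $x\in E$ define

$$\beta(x,\ell)^2:=\inf_V\ \ell^{-n-2}\!\int\operatorname{dist}(y,V)^2\,\eta_0\Big(\frac{|y-x|}\ell\Big)d\mu(y),\qquad b(x,\ell):=\sup_{L\ge\ell}\Big(\frac\ell L\Big)^\alpha\beta(x,L),$$

where $V$ ranges over affine $n$-planes. Both quantities are bounded and continuous in $(\mu,x,\ell)$.

We use the standard comparison of planes: the minimizing planes of two nested balls of comparable radii $L$ differ on these balls by at most $CL$ times the sum of their $\beta$'s. It holds because Ahlfors regularity provides $n+1$ quantitatively affinely independent points of $E$ that are close to both planes.

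The following argument with normalized heights follows the scheme of [12]. We include it in the form we need.

**Lemma 2.3.** *There is $\delta_0>0$ such that $b(x,\ell)\le\delta_0$ implies $b(x,\ell')=(\ell'/\ell)^\alpha\, b(x,\ell)$ for all $\ell'\le\ell$.*

*Proof.* By iteration it suffices to show that if $\mu_i\in\mathcal R_0$ and $0<\delta_i:=b(0,1)\to0$, then $\sup_{1/2\le\ell\le1}\beta(0,\ell)=o(\delta_i)$ along a subsequence. Let $V_i$ be the minimizing plane for $\beta(0,1)$, rotated to be parallel to $\mathbb R^n$, and let $u_i$ be the normal displacement from $V_i$ divided by $\delta_i$. Comparison of planes gives

$$\int_{B_L}|u_i|^2\,d\mu_i\le CL^{n+2+2\alpha}\qquad(L\ge1). \tag{7}$$

By Lemma 2.2 we may assume that $\mu_i$ tends to a flat measure $\sigma$ on $\mathbb R^n$, and that $u_i\mu_i\to w\sigma$ with $w$ obeying the same bound.

Let $u$ be a component of $u_i$ and put

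$$\mathcal E_L(u,f):=\iint_{B_L\times B_L}\frac{(u(x)-u(y))(f(x)-f(y))}{|x-y|^{n+1}}\,d\mu_i\,d\mu_i .$$

Suppose $\operatorname{supp}f\subset B_R$, $\int f\,d\mu_i=0$ and $L\ge2R\ge 2$. The normal components of (1) say that $\mathcal E_L(u,f)\to0$ as $L\to\infty$. Estimating the tail, with the mean zero property used on the term containing $u(y)$, we get

$$|\mathcal E_L(u,f)|\le C\int|f(x)|\int_{B_L^c}\Big(\frac{|u(x)|}{|y|^{n+1}}+\frac{R|u(y)|}{|y|^{n+2}}\Big)d\mu_i\,d\mu_i\le \frac CL\|fu\|_{L^1}+CRL^{\alpha-1}\|f\|_{L^1}. \tag{8}$$

Take $f=\zeta^2v$, where $\zeta$ is a cutoff and $v$ is $u$ minus its mean for $\zeta^2\mu_i$. The identity

$$(v_x-v_y)(\zeta_x^2v_x-\zeta_y^2v_y)=(\zeta_xv_x-\zeta_yv_y)^2-v_xv_y(\zeta_x-\zeta_y)^2$$

together with (7) and (8) gives $\mathcal E_R(u,u)\le C_R$ for every $R$.

Next let $f\in C_c^\infty$ have mean zero for $\sigma$, and correct it by $o(1)$ times a fixed bump to have mean zero for $\mu_i$. By Cauchy–Schwarz, the pairs with $|x-y|<\epsilon$ contribute $O(\sqrt\epsilon)$ to $\mathcal E_L(u,f)$, uniformly in $i$. So we may let $i\to\infty$ and then $L\to\infty$ in (8), obtaining $\int w\,(-\Delta)^{1/2}f=0$. This extends to Schwartz functions of mean zero, for which $(-\Delta)^{1/2}f=O(|x|^{-n-2})$. Thus $\hat w$ is supported at the origin, and $w$ is affine by (7).

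Extend $w$ to be constant in the normal directions. By the energy bound, $u_i-w$ is within $C\sqrt\epsilon$ in $L^2(\mu_i|_{B_2})$ of its smooth local averages at scale $\epsilon$. These averages tend uniformly to zero as $i\to\infty$. Hence $\int_{B_2}|u_i-w|^2d\mu_i\to0$, and the planes $\{u_i=w\}$ prove the claim. □

Define the *regularity scale* $r(x):=\sup\{\ell:b(x,\ell)\le\delta_0\}\in[0,\infty]$, with $\sup\emptyset=0$. Then $b(x,\ell)<\delta_0$ for $\ell<r(x)$ and $b(x,\ell)>\delta_0$ for $\ell>r(x)$, so $r$ is continuous in $(\mu,x)$. By Lemmas 2.2 and 2.3, $S=\{r=0\}$, and $r(x)=\infty$ if and only if $\mu$ is flat. Continuity and compactness give $r\ge r(x)/2$ on $E\cap B(x,c\,r(x))$, and in particular

$$\operatorname{dist}(x,S)\ge c\,r(x). \tag{9}$$

Every ball $B(x,\ell)$ with $x\in E$ contains a point where $r\ge c\ell$. Otherwise a rescaled limit would have $r\equiv0$, contrary to Lemma 2.2. Thus $S$ is porous in the Ahlfors regular set $E$, and the usual iteration gives $\gamma>0$ such that

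$$\mu\{y\in B(x,\ell):\operatorname{dist}(y,S)<\epsilon\ell\}\le C\epsilon^\gamma\ell^n,\qquad \dim_HS\le n-\gamma. \tag{10}$$

**Proposition 2.4.** *Suppose $r(x_0)\ge\ell>0$. In $B(x_0,c\ell)$ the set $E$ is a $C^{1,\alpha}$ graph with tangent projections $P_x$, and $\mu=\rho\mathcal H^n|_E$, where*

$$|P_x-P_y|+|\rho(x)-\rho(y)|\le C\Big(\frac{|x-y|}\ell\Big)^\alpha,\qquad|\nabla_xh(x,t)|\le C\Big(\frac t\ell\Big)^\alpha \tag{11}$$

*for $x,y$ on the graph. Moreover, if $X\to x_0$ with $X\notin E$, and $\bar x\in E$ is nearest to $X$, then*

$$h(X)-h(x_0)=(c_n\rho(x_0)+o(1))\,|X-\bar x|,\qquad\nabla h(X)=c_n\rho(x_0)\frac{X-\bar x}{|X-\bar x|}+o(1). \tag{12}$$

*Proof.* Take $x_0=0$ and $\ell=1$. For $x\in E$ near $0$ we have $\beta(x,s)\le Cs^\alpha$. By comparison of planes, the minimizing planes converge as $s\to0$ to a plane through $x$, whose projection $P_x$ satisfies

$$|P_x-P_y|\le C|x-y|^\alpha,\qquad |(I-P_x)(y-x)|\le C|x-y|^{1+\alpha}.$$

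So $E$ is locally a graph over its projection by $P_0$. That projection contains a ball $D$ of radius $c$ about $0$. Otherwise, over a point nearest to an omitted one, the tangent measures would live in a half-plane, whereas they are flat.

Write the graph as $F(u)=(u,g(u))$ with $g(0)=0$ and $Dg(0)=0$, and write $\mu|_{F(D)}=F_\#(\tilde\rho\,du)$. The function $h\circ F$ is constant, and the rest of $\mu$ contributes a smooth function to $h$ near $0$. Hence

$$\int_D|F(u)-F(v)|^{1-n}\tilde\rho(v)\,dv=\text{(affine function of }u)+O(|u|^{1+\alpha}).$$

We claim that the same holds for $I(u):=\int_D|u-v|^{1-n}\tilde\rho(v)\,dv$. The two kernels differ by $\Theta(u-v,g(u)-g(v))$, where $\Theta(z,\zeta)=(|z|^2+|\zeta|^2)^{(1-n)/2}-|z|^{1-n}$. The region $|v|\le2|u|$ contributes $O(|u|^{1+2\alpha})$. For $|v|>2|u|$, replacing $g(u)$ by $0$ costs $C|u|^{1+\alpha}|v|^{\alpha-n}$, and

$$|D_u^j\Theta(u-v,-g(v))|\le C|v|^{2\alpha+1-n-j},\qquad j=0,1,2.$$

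These bounds are integrable because $2\alpha>1$, and Taylor's formula proves the claim.

Let $\Phi_s(z)=s^{-n}e^{-\pi|z|^2/s^2}$ and $\Psi=\Phi_{s'}(w-\cdot)-\Phi_s$, where $|w|\le s$ and $s/2\le s'\le s$. Then $(-\Delta)^{1/2}\Psi$ is bounded by $Cs(s+|u|)^{-n-2}$ and annihilates affine functions. Since $\tilde\rho\mathbf 1_D$ is a multiple of $(-\Delta)^{1/2}I$, we get $|\int_D\Psi\tilde\rho|\le Cs^\alpha$. Returning to the graph costs $O(s^\alpha)$, so

$$|\Phi_{s'}*\mu(x)-\Phi_s*\mu(0)|\le Cs^\alpha\qquad(x\in E\cap B_s).$$

The same holds with $0$ replaced by any nearby point of $E$. Thus $\rho=\lim_{s\to0}\Phi_s*\mu$ exists and is $\alpha$-Hölder.

The kernel of $\partial_t\nabla_xh$ is odd. Comparing $\mu$ with its tangent measure at $x$ therefore gives $|\partial_t\nabla_xh(x,t)|\le Ct^{\alpha-1}$. So $\nabla_xh(x,t)$ converges uniformly on the graph at rate $t^\alpha$, and the limit is $0$ by (5). Finally, (12) follows from Lemma 2.1 applied to $\mu_{\bar x,|X-\bar x|}$. □

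We call the connected components of $E\setminus S$ *sheets*. The potential is constant on each sheet.

## 3 The Varifold Inequality

*Proof of Theorem* 1.4. Let $g_\ell(z)=e^{-2|z|^2/\ell^2}$. We have $H_t=-D^2k_t$, where

$$k_t(x-y)=\frac{(|x-y|^2+t^2)^{(1-n)/2}}{n-1}=c\int_0^\infty e^{-t^2/\ell^2}\int_{\mathbb R^d}g_\ell(z-x)\,g_\ell(z-y)\,dz\,\frac{d\ell}{\ell^{n+d}} .$$

Hence for every bounded vector field $T$,

$$\iint T(x)\cdot H_t(x-y)T(y)\,d\nu\,d\nu=c\int_0^\infty e^{-t^2/\ell^2}\int_{\mathbb R^d}\Big|\int T(y)\cdot\nabla g_\ell(z-y)\,d\nu(y)\Big|^2dz\,\frac{d\ell}{\ell^{n+d}}\ge0. \tag{13}$$

For projections $P,Q$ of rank $n$ and $1\le m\le n$, define a matrix $M_m(P,Q)$ by

$$v\cdot M_m(P,Q)\,w:=\big\langle\iota_v\circ\Lambda^mP,\ \iota_w\circ\Lambda^mQ\big\rangle .$$

Here $\Lambda^mP$ is the induced projection of $\Lambda^m\mathbb R^d$, $\iota_v$ is interior multiplication, and the bracket is the Hilbert–Schmidt product. Expanding that product in a basis writes $M_m(P,Q)$ as a finite sum of terms $T(P)\otimes T(Q)$. Also $M_1(P,Q)=PQ$. Set

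$$M:=\sum_{m=1}^n\Big(\int_0^1u^{m-1}(1-u)^{n-m}\,du\Big)M_m .$$

The coefficient of $M_1$ is $1/n$, so (13) gives

$$\iint M(P_x,P_y):H_t(x-y)\,d\nu\,d\nu\ge\frac1n\iint(P_xP_y):H_t(x-y)\,d\nu\,d\nu\ge0 .$$

Since $H_t$ is even and symmetric, it remains to show that $\mathsf B:H_t\ge0$ for $\mathsf B:=\frac12(P+Q-M-M^T)$. By the formula for $H_t$, this follows from

$$(n+1)\,\mathsf B\le(\operatorname{tr}\mathsf B)\,I,\qquad \operatorname{tr}\mathsf B\ge0. \tag{14}$$

Choose orthonormal bases $(e_i)$ and $(f_i)$ of the ranges of $P$ and $Q$ with $e_i\cdot f_j=\lambda_i\delta_{ij}$ and $0\le\lambda_i\le1$. Then

$$M_m=\sum_i\lambda_i\,\sigma_{m-1}\big((\lambda_j^2)_{j\ne i}\big)\,e_i\otimes f_i,$$

where $\sigma_k$ is the elementary symmetric polynomial. Put

$$F(u)=\prod_j\big(1-u(1-\lambda_j^2)\big),\qquad F_i(u)=\prod_{j\ne i}\big(1-u(1-\lambda_j^2)\big),\qquad\chi=\int_0^1F\le 1 .$$

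Then $M=\sum_i\lambda_i\big(\int_0^1F_i\big)\,e_i\otimes f_i$. Moreover

$$\sum_i\Big(\chi-\lambda_i^2\int_0^1F_i\Big)=\int_0^1(1-u)\sum_i(1-\lambda_i^2)F_i\,du=-\int_0^1(1-u)F'\,du=1-\chi,$$

and therefore $\operatorname{tr}\mathsf B=n-\sum_i\lambda_i^2\int_0^1F_i=(n+1)(1-\chi)$.

The matrix $\mathsf B$ vanishes on the orthogonal complement of the two ranges. The nonzero vectors among $e_i\pm f_i$ are eigenvectors, with eigenvalues

$$\omega=\frac{1+\lambda}2\Big(1-\lambda\int_0^1F_i\Big),\qquad\lambda=\pm\lambda_i .$$

With $G=1-F_i$ and $p(u)=1+(1+\lambda)(1-2u)$, a direct computation gives

$$1-\chi-\omega=\frac{1-\lambda}2\int_0^1G(u)\,p(u)\,du .$$

The function $F_i$ is convex on $[0,1]$, being a product of nonnegative nonincreasing affine functions. So $G$ is concave and nonnegative with $G(0)=0$, and $G(u)/u$ is nonincreasing. Let $u_0=\sup\{u\le1:p(u)>0\}$. Since $p$ is nonincreasing,

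$$\int_0^1G\,p\,du\ge\frac{G(u_0)}{u_0}\int_0^1u\,p(u)\,du=\frac{G(u_0)}{u_0}\cdot\frac{2-\lambda}6\ge0 .$$

Thus every eigenvalue of $\mathsf B$ is at most $1-\chi$, which proves (14). □

## 4 Cycles in the Support

We first need to know that a non-flat measure spans more than $n+1$ dimensions. The idea of maximizing $|\nabla h|$ over a compact family of measures comes from [9].

**Lemma 4.1.** *If $\mu\in\mathcal R$ is supported in an $(n+1)$-plane, then $\mu$ is flat.*

*Proof.* We may take $d=n+1$. Restrict $h$ to $\mathbb R^{n+1}$, where $\Delta h=c\mu$. Near a regular point $x_0$, the function equal to $\pm(h-h(x_0))$ on the two sides of $E$ is $C^1$ by (12), hence harmonic. So $q=|\nabla h|^2$ extends to a smooth subharmonic function on $\mathbb R^{n+1}\setminus S$. This set is connected because $\mathcal H^n(S)=0$.

Suppose non-flat measures exist, and let $m$ be the supremum of $q$ over all of them and all points off $S$. Normalize a maximizing sequence so that the points are at the origin and $\min_{y\in E_i}(|y|+r(y))=1$. A limit $\mu$ has the same normalization, so it is not flat, and none of the singular sets meets $B_1$. Since $q_i\to q$ boundedly almost everywhere, the sub-mean value inequality gives $q(0)\ge m$.

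By the strong maximum principle $q\equiv m$, so the local harmonic functions are affine. By connectedness, $\nabla h=\pm p$ almost everywhere for a fixed vector $p$. Then $h=\varphi(p\cdot x)$ with $\varphi$ convex and $|\varphi'|=1$. Hence $\mu$ is flat, a contradiction. □

Let $W\subset\mathbb R^{d+1}$ be a subspace of dimension $n+1$. By (4), for $X\notin E$,

$$\operatorname{tr}_WD^2h(X)=(n+1)\int\frac{\operatorname{dist}(y,X+W)^2}{|X-y|^{n+3}}\,d\mu(y)\ge0 .$$

This is the $(n+1)$-plurisubharmonicity of Riesz potentials recorded by Harvey and Lawson [6]. For non-flat measures it is strict. Indeed, $\int\operatorname{dist}(y,X+W)^2(1+|y|)^{-n-3}d\mu(y)$ is continuous on the compact set of $(\mu,X,W)$ with $\mu\in\mathcal R_0$, $r(0)\le1$ and $|X|\le1$, and it is positive there by Lemma 4.1. Rescaling by $1+|X|$ gives

$$\operatorname{tr}_WD^2h(X)\ge\frac c{1+|X|}\qquad\text{whenever }\mu\in\mathcal R_0,\ r(0)\le1. \tag{15}$$

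We now combine (15) with the maximum principle on minimal currents, as in [5]. We use slicing, the cone construction, and the existence of mass minimizers with prescribed boundary for rectifiable chains modulo 2 ([4], [2, 4.2.26]). A union $M$ of sheets defines such a chain $[M]$ of locally finite mass, whose boundary is supported in $\overline M\cap S$.

**Proposition 4.2.** *There is $L_0=L_0(n,d,A)$ with the following property. Let $\mu\in\mathcal R$ be non-flat, let $M$ be a union of sheets on which $h$ takes a single value, and let $x_0\in M$. Then $\partial[M]$ does not vanish in $B(x_0,L_0r(x_0))$.*

*Proof.* Normalize so that $x_0=0$, $r(0)=1$ and $h(0)=0$, and suppose $\partial[M]=0$ in $B_{L_0}$. Let

$$F(X):=h(X)-\kappa\,t\log(1+|X|^2).$$

By (15) we can fix $\kappa=\kappa(n,d,A)>0$ so that $\operatorname{tr}_WD^2F>0$ almost everywhere, for every $W$. The mollifications $F_\sigma$ then have this property at every point.

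Choose $L\in(L_0/2,L_0)$ so that $\partial[M\cap B_L]$ is a cycle of finite mass supported in $\overline M\cap\partial B_L$. Add to $[M\cap B_L]$ the cone over this cycle with vertex $(0,L)\in\mathbb R^{d+1}$, and call the resulting $n$-cycle $Z$. A point $X=((1-\lambda)y,\lambda L)$ of the cone satisfies $|X|\ge L/\sqrt2$ and $h(X)\le C|X-y|=C\sqrt2\,t$. If $L_0$ is large, it follows that $F\le0$ on the support of $Z$.

Let $N$ be a compactly supported mass minimizing $(n+1)$-chain with $\partial N=Z$. Take $\tau>\max_{\operatorname{supp}Z}F_\sigma$ and a smooth nondecreasing $\theta$ vanishing exactly on $(-\infty,\tau]$. The first variation of $N$ along $\theta(F_\sigma)\nabla F_\sigma$ is zero. With $W$ the tangent plane of $N$, this reads

$$\int\Big(\theta(F_\sigma)\operatorname{tr}_WD^2F_\sigma+\theta'(F_\sigma)\,|\nabla_WF_\sigma|^2\Big)\,d\|N\|=0 .$$

Thus $F_\sigma\le\tau$ on the support of $N$, and in the limit $F\le0$ there.

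By (12) and the inequality $|t|\le\operatorname{dist}(X,E)$, we have $F>0$ off $E$ in a neighborhood of the origin. Since $\mathcal H^{n+1}(E)=0$, the chain $N$ vanishes in that neighborhood. So does $\partial N=Z$, which is absurd. □

**Corollary 4.3.** *Let $\mu\in\mathcal R$ be non-flat. For every regular point $x$, the closure of its sheet meets $S\cap B(x,L_0r(x))$. Hence $S\neq\emptyset$ and*

$$c\,r(x)\le\operatorname{dist}(x,S)\le L_0\,r(x). \tag{16}$$

*Moreover $\mathcal H^{n-1}(S\cap B)>0$ for every ball $B$ centered on $S$.*

*Proof.* Only the last assertion needs proof. Suppose $\mathcal H^{n-1}(S\cap B)=0$, and let $M$ be a sheet. Cover the part of $S$ in a compact subset of $B$ by finitely many balls with radii satisfying $\sum\ell_k^{n-1}<\epsilon$. By the coarea formula and the upper growth bound, we may enlarge each radius by a factor of at most $2$ so that the spheres meet $M$ in total $\mathcal H^{n-1}$ measure at most $C\epsilon$. Removing these balls from $M$ and letting $\epsilon\to0$ shows that $\partial[M]=0$ in $B$. In view of (9), this contradicts Proposition 4.2 for $x_0$ close to the center of $B$. □

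The following is a form of Federer's dimension reduction [3].

**Lemma 4.4.** *Let $\mathcal F\subset\mathcal R_0$ be a family of cones. Suppose each member has, at each point of its support, a tangent measure in $\mathcal F$. Then every member of $\mathcal F$ is flat.*

*Proof.* Otherwise choose a non-flat $\mu\in\mathcal F$ that is invariant under translations along a subspace $V$ of the largest possible dimension. Then $V\subset S$. A tangent measure at a point $x\in S\setminus V$ would be non-flat and invariant along $V+\mathbb Rx$, so $S=V$. By (10) and Corollary 4.3, $\dim V=n-1$.

Thus $E$ is a finite union of half-planes with edge $V$, and $h$ is constant on $E$. There are at least two half-planes by Lemma 2.2. The union of two of them has no boundary modulo 2, contrary to Proposition 4.2. □

## 5 The Singular Set

We first show that the first variation of $P\mu$ is large near $S$ at every scale.

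**Lemma 5.1.** *For $\mu\in\mathcal R$, $x\in S$ and $\ell>0$,*

$$\int_{B(x,\ell)}\Big|\int P_y\nabla g_\ell(z-y)\,d\mu(y)\Big|^2dz\ge c\,\ell^{\,2n+d-2}.$$

*Proof.* If $\mu_i\to\mu$, then $P^i\mu_i\to P\mu$, because the tangent planes converge near regular points by Proposition 2.4 and $\mu(S)=0$. By scaling and compactness it suffices to exclude that the left side vanishes for $x=0\in S$ and $\ell=1$.

In that case the real analytic function $g_1*\operatorname{div}(P\mu)$ vanishes identically, so $\operatorname{div}(P\mu)=0$. Then $\mu$ is the weight of a stationary rectifiable varifold whose density is bounded below. By the monotonicity formula all its tangent measures are stationary cones [13, §§17, 19]. Lemma 4.4, applied to the stationary cones in $\mathcal R_0$, shows that they are flat. This contradicts $0\in S$. □

Let $N_R(\ell)$ be the largest number of points of $S\cap B_R$ with mutual distances greater than $2\ell$.

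**Proposition 5.2.** *There is $C_1\geq 2$ such that, if $\mu\in\mathcal R$, $0\in S$ and $0<\delta<C_1^{-2}$, then*

$$\int_{C_1\delta}^{1/C_1}\ell^{\,n-1}N_1(\ell)\,\frac{d\ell}\ell\le C\big(1+\delta^{\,n-1}N_4(\delta)\big). \tag{17}$$

*Proof.* Write $D=\operatorname{dist}(\cdot,S)$. Let $\phi=\zeta\xi$, where $\zeta$ is a Lipschitz cutoff with $\mathbf 1_{B_2}\le\zeta\le\mathbf 1_{B_3}$ and $\xi=\min\{1,(D/\delta-1)_+\}$. Put $k_{xy}=P_x:H_t(x-y)$.

*Step 1.* We claim that

$$\iint\phi_x^2\,k_{xy}\,d\mu\,d\mu=\int\phi^2\,P:D_x^2h(\cdot,t)\,d\mu\longrightarrow0\qquad\text{as }t\to0. \tag{18}$$

In this step constants may depend on $\delta$. The set $E\cap\operatorname{supp}\phi$ is covered by finitely many $C^{1,\alpha}$ charts $F$. After a partition of unity, the integral is a sum of terms $\int G\cdot\partial_jv_t\,du$, where $v_t=\nabla_xh(F(u),t)$ and $G\in C_c^\alpha$ by (11). We have $|v_t|\le Ct^\alpha$ by (11), and $|Dv_t|\le C/t$ by (4). Mollify $G$ at scale $s=t^{1+\alpha}$ and integrate the mollified part by parts. This bounds each term by $C(s^\alpha/t+s^{\alpha-1}t^\alpha)=Ct^{5/16}$, which proves (18).

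*Step 2.* Symmetrization gives

$$2\iint(\phi_x^2-\phi_x\phi_y)\,k_{xy}=\iint(\phi_x-\phi_y)^2k_{xy}+\iint\phi_y(\phi_x-\phi_y)(k_{xy}-k_{yx}).$$

If $\phi_y>0$, then $\delta\le D(y)\le3$. By (11), (16) and the definition of $\phi$, both $|P_x-P_y|$ and $|\phi_x-\phi_y|$ are then at most $Cm_{xy}$, where $m_{xy}=\min\{1,|x-y|/D(y)\}^\alpha$. Since $|H_t(z)|\le C|z|^{-n-1}$, the right side is bounded in absolute value, uniformly in $t$, by

$$C\int_{\{\phi_y>0\}}\int\frac{\big(|\zeta_x-\zeta_y|+\zeta_x|\xi_x-\xi_y|\big)\,m_{xy}}{|x-y|^{n+1}}\,d\mu(x)\,d\mu(y).$$

The part containing $|\zeta_x-\zeta_y|$ is at most $C\int_{B_3}\log(6/D)\,d\mu$, which is bounded by (10). In the other part the numerator is at most $\min\{1,|x-y|/\delta\}^{1+\alpha}$, and it vanishes unless $x$ or $y$ lies in $B_3\cap\{D<2\delta\}$. That part is therefore at most $C\delta^{-1}\mu(B_3\cap\{D<2\delta\})\le C\delta^{n-1}N_4(\delta)$. Together with (18),

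$$\limsup_{t\to0}\iint\phi_x\phi_y\,k_{xy}\,d\mu\,d\mu\le C\big(1+\delta^{n-1}N_4(\delta)\big).$$

*Step 3.* Apply Theorem 1.4 to $\nu=\phi\mu$, and (13) to the columns of $P$. Letting $t\to0$ yields

$$\int_0^\infty\int_{\mathbb R^d}\Big|\int P_y\nabla g_\ell(z-y)\,\phi(y)\,d\mu(y)\Big|^2dz\,\frac{d\ell}{\ell^{n+d}}\le C\big(1+\delta^{n-1}N_4(\delta)\big).$$

Let $x\in S\cap B_1$ and $z\in B(x,\ell)$. By (10), deleting $\phi$ changes the inner integral by at most $C\ell^{n-1}((\delta/\ell)^\gamma+\ell)$. So if $C_1$ is large, Lemma 5.1 remains true with $\phi\mu$ in place of $\mu$ for $C_1\delta\le\ell\le1/C_1$. Summing over $N_1(\ell)$ disjoint balls gives (17). □

*Proof of Theorem* 1.1. In view of Proposition 2.4, (10) and Corollary 4.3, it remains to prove the lower bound on the Hausdorff content. We claim that for every $\Lambda$ there is $\delta\in(0,1)$ such that $\delta^{n-1}N_4(\delta)\ge\Lambda$ for all $\mu\in\mathcal R$ with $0\in S$.

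If not, take counterexamples $\mu_i\to\mu$ with $\delta_i\to0$. Then $0\in S$. By (16) and the continuity of $r$, every point of $S$ is a limit of singular points of the $\mu_i$, so $N_1(\ell)$ is lower semicontinuous along the sequence. Fatou's lemma and (17) give $\int_0^{1/C_1}\ell^{n-1}N_1(\ell)\,d\ell/\ell<\infty$ for $\mu$. Hence $\liminf_{\ell\to0}\ell^{n-1}N_1(\ell)=0$ and $\mathcal H^{n-1}(S\cap B_1)=0$. This contradicts Corollary 4.3.

Take $\Lambda=2\cdot5^{n-1}$ and $\kappa=\delta/5$, and define $\varepsilon$ by $\kappa^{-\varepsilon}=2$. By scaling, every closed ball of radius $\ell$ centered on $S$ contains at least $\kappa^{-(n-1+\varepsilon)}$ disjoint closed balls of radius $\kappa\ell$ centered on $S$. Iterating from $\overline B(x,\ell/2)$ produces a Cantor set in $S\cap B(x,\ell)$. Its natural probability measure gives mass at most $C(s/\ell)^{n-1+\varepsilon}$ to balls of radius $s$. The content bound follows, after decreasing $\varepsilon$.

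Finally, by Lemma 2.2 every point near which $E$ is a $C^1$ submanifold of dimension $n$ is regular. This gives the last assertion. □

## 6 Dimensions Two and Three

Let $n=3$. For $0<a<b$, let $\eta_{a,b}$ be a radial cutoff with values in $[0,1]$, equal to $1$ for $a\le|x|\le b$, supported in $a/2\le|x|\le2b$, and with $|\nabla\eta_{a,b}|\le C/|x|$. We integrate the quantity $X\cdot\nabla h-h$, familiar from the monotonicity formula of Weiss [16], against $|x|^{-4}\mu$.

**Lemma 6.1.** *Let $\mu_i\in\mathcal R_0$ have potentials $h_i$ with $h_i(0)=0$. Suppose $b_i/a_i\to\infty$ and*

$$-\int\eta_{a_i,b_i}\,\frac{h_i}{|x|^4}\,d\mu_i\le1 .$$

*Then there are $\ell_i\in[a_i,b_i]$ such that a subsequence of $(\mu_i)_{0,\ell_i}$ converges to a cone.*

*Proof.* We drop the index for the moment. The construction of $h$ gives, for $X\notin E$,

$$X\cdot\nabla h(X)-h(X)=\int G(X,y)\,d\mu(y),\qquad G(X,y)=\frac{X\cdot(X-y)}{|X-y|^4}+\frac1{2|X-y|^2}-\frac1{2|y|^2}.$$

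Put $\Gamma_{xy}=|x|^{-4}G(x,y)$, $w=\log(|x|/|y|)$ and $s=x\cdot y/(|x||y|)$. For $|w|\ge1$ one has $|\Gamma_{xy}|\le C|x|^{-3}|y|^{-3}e^{-|w|}$. Using $|x-y|^2=2|x||y|(\cosh w-s)$, one finds $\frac12(\Gamma_{xy}+\Gamma_{yx})=|x|^{-3}|y|^{-3}Q(s,w)$, where

$$Q=\frac{\cosh w-s\cosh2w}{4(\cosh w-s)^2}+\frac{\cosh2w}{4(\cosh w-s)}-\frac{\cosh w}2=\frac{s\,(1-s\cosh w)}{2(\cosh w-s)^2}.$$

Note that $|Q|\le C/(\cosh w-s)$.

Integrate the identity for $G$ at $X=(x,t)$ against $\eta|x|^{-4}\mu$, symmetrize, and let $t\to0$. By (5) on the left and dominated convergence on the right,

$$-\int\eta\,\frac h{|x|^4}\,d\mu=\frac12\iint(\eta_x\Gamma_{xy}+\eta_y\Gamma_{yx})\,d\mu\,d\mu=\iint Q\,\frac{\eta_x\eta_y}{|x|^3|y|^3}\,d\mu\,d\mu+O(1), \tag{19}$$

uniformly in $a$ and $b$. To check the error term, note that its integrand is half of $\eta_x(1-\eta_y)\Gamma_{xy}+\eta_y(1-\eta_x)\Gamma_{yx}$. For $|w|\ge1$, the decay in $w$ makes its integral bounded. For $|w|<1$, it is $O(|x|^{-4}|x-y|^{-2})$ and vanishes unless $|x|$ is comparable to $a$ or $b$.

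The kernel $Q$ is positive definite in every ambient dimension. Indeed,

$$2Q=s\,\partial_w^2\log(\cosh w-s)=s\operatorname{sech}^2w-\sum_{k\ge1}\frac{s^{k+1}}k\,\partial_w^2\operatorname{sech}^kw .$$

With $\psi_k(u)=u^ke^{-u^2}$, the function $\operatorname{sech}^kw$ is a positive multiple of $\int_0^\infty\psi_k(|x|/\ell)\,\psi_k(|y|/\ell)\,d\ell/\ell$. Applying $-\partial_w^2$ amounts to applying $\ell\partial_\ell$ to both factors. Define

$$J_k(\nu,\ell):=\int\psi_k\Big(\frac{|x|}\ell\Big)\Big(\frac x{|x|}\Big)^{\otimes(k+1)}\frac{d\nu(x)}{|x|^3}.$$

Replace $s$ by $\lambda s$ with $\lambda<1$, integrate term by term, discard the nonnegative first term, and let $\lambda\uparrow1$. We obtain constants $c_k>0$ such that

$$\iint Q\,\frac{\eta_x\eta_y}{|x|^3|y|^3}\,d\mu\,d\mu\ge\int_0^\infty\sum_{k\ge1}c_k\,\big|\ell\,\partial_\ell J_k(\eta\mu,\ell)\big|^2\,\frac{d\ell}\ell .$$

By (19) and the hypothesis, the right side is bounded along our sequence. So there are intervals $[\ell_i/L_i,\ell_iL_i]\subset[a_i,b_i]$, with $L_i\to\infty$, whose contribution tends to zero. For a limit $\sigma$ of $(\mu_i)_{0,\ell_i}$, each quantity

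$$J_k(\sigma,\ell)=\int x^{\otimes(k+1)}|x|^{-4}e^{-|x|^2}\,d\sigma_{0,\ell}(x),\qquad k\geq1,$$

is then independent of $\ell$. Contracting two indices shows that all moments of the finite measures $|x|^{-2}e^{-|x|^2}\sigma_{0,\ell}$ are independent of $\ell$. These measures have Gaussian tails, so their moments determine them. Hence $\sigma$ is a cone. □

*Proof of Theorem* 1.2. Suppose first that $n=3$. If $\mu$ is a cone, then $h-h(0)$ is homogeneous of degree one. It is also constant along the ray through any regular point, so it vanishes on $E$. Lemma 6.1, with $b_i\to0$, then provides a conical tangent measure at every point of $E$. By Lemma 4.4 all cones in $\mathcal R$ are flat, which is (iii).

Limits of rescalings about singular points are not flat. Lemma 6.1 therefore yields $\lambda=\lambda(d,A)$ such that, for every $x_0\in S$ and $a>0$,

$$\int\eta_{a,\lambda a}(y-x_0)\,\frac{h(x_0)-h(y)}{|y-x_0|^4}\,d\mu(y)>1 .$$

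Since $\mu(S)=0$, there is a regular point $y$ with $|y-x_0|\le2\lambda a$ and $h(y)\le h(x_0)-ca$. The potential is constant on the closure of the sheet of $y$. By Corollary 4.3 and (9), this closure contains a point $x_1\in S$ with

$$|x_1-x_0|\le Ca,\qquad h(x_1)\le h(x_0)-ca .$$

Iterate, join the points $x_j$ by segments traversed in time $a$, and let $a\to0$. The Arzelà–Ascoli theorem gives a Lipschitz curve $\Upsilon:[0,\infty)\to S$ with $\Upsilon(0)=x_0$ and

$$h(\Upsilon(\tau))-h(\Upsilon(\tau'))\le-c\,(\tau-\tau')\qquad(\tau>\tau'). \tag{20}$$

As $h$ is Lipschitz, $\Upsilon$ is bi-Lipschitz.

If $n=2$, consider $\mu\times\mathcal L^1$ on $\mathbb R^{d+1}$. The identity $\int_{\mathbb R}(a^2+\tau^2)^{-2}d\tau=\frac\pi2a^{-3}$ shows that its Riesz transform with the three-dimensional kernel $K_t$ equals $(\frac\pi2\nabla_xh(x,t),0)$ modulo constants. By (5), the product is reflectionless with potential $\frac\pi2h$. It is Ahlfors regular, and its singular set is $S\times\mathbb R$. So (iii) holds for $\mu$, and projecting the curve found above gives a curve in $S$ satisfying (20).

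It remains to show that (20) is incompatible with (i) and (ii), since $S\neq\emptyset$ for non-flat $\mu$. In case (ii), the regular points are dense and $h$ is constant on each sheet, so $h$ takes finitely many values on $E$. This contradicts (20).

In case (i), note that $K_t(z)$ is the average of $K(z)\mathbf 1_{|z|>tu}$ with respect to a fixed probability measure in $u$. The integrals in (2) are bounded in $\epsilon$ by Lemma 2.1. Hence (2) implies $\nabla_xh(x,t)-\nabla_xh(x',t)\to0$ as $t\to0$ for all $x,x'\in E$. Taking $x'$ regular and using (11), we get $\nabla_xh(x,t)\to0$ for every $x\in E$. By dominated convergence,

$$h(\Upsilon(1))-h(\Upsilon(0))=\lim_{t\to0}\int_0^1\nabla_xh(\Upsilon(\tau),t)\cdot\Upsilon'(\tau)\,d\tau=0,$$

which again contradicts (20). □
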